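\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title[Convex order and optimal auctions]{Convex order and optimal multi-item\\ auctions without ironing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\mc=\mathcal
\def\ed{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{abstract}
For a single item and regular value distributions, Myerson showed that
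the global incentive constraints play no role in the design of a
revenue-maximizing auction. With several items, dropping these
constraints has been justified only case by case. We prove that it is
legitimate for any number of bidders and any number of items, when the
values are independent and their densities belong to a class containing
the uniform laws on intervals $[0,b]$ and all log-concave Beta laws.
In this setting every optimal auction allocates each item according to
a virtual value that needs no ironing. The proof replaces a locally
incentive compatible allocation by a truthful one which it dominates in
increasing convex order. For one buyer with uniform values, we also show
that a submodular price schedule is optimal as soon as its Laguerre
cells satisfy explicit volume conditions. Hence the Straight-Jacket
Auction is optimal whenever its prices are submodular. Together with
published computations, this extends its optimality from six to twelve
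items.
\end{abstract}

\maketitle

\section{Introduction}

Selling $n$ items to $m$ bidders so as to maximize the expected revenue
is one of the basic problems of mechanism design. For $n=1$ it was solved
by Myerson \cite{Myerson}. His method keeps only the local incentive
constraints, integrates by parts, and gives the item to the bidder with
the highest \emph{virtual value}. Under a simple regularity condition on
the densities the outcome is truthful. Otherwise the virtual values must
be corrected by a procedure known as ironing.

For $n\geq2$, truthfulness requires the utility of each bidder to be a
convex function of her vector of values. This constraint is a main
source of difficulty, and it often binds \cite{RochetChone}. Many of the
known exact solutions were obtained by dropping it, solving the relaxed
problem explicitly, and observing that the solution happens to be convex
\cite{DDT13,GK,GK2}. Explicit solutions are rare, however, and this leads
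to the problem studied here.

\begin{question}\label{ques:main}
Is there a regularity condition on the densities, satisfied in particular
by the uniform law, under which the convexity constraint can be dropped
for any number of bidders and any number of items?
\end{question}

We answer this question in the affirmative. To the best of our knowledge
it was open even for independent uniform values on $[0,1]$, both for one
buyer and $n\geq7$ items, and for two bidders and two items.

\subsection{The auction problem}\label{sec:model}
Bidder $i$ has additive values $x^i\in X^i\coloneqq\prod_{j=1}^n[0,b^i_j]$.
All the $x^i_j$ are independent, and we denote by $\rho^i$ the law of
$x^i$. An allocation rule is a measurable map
$a:\prod_iX^i\to[0,1]^{m\times n}$ with $\sum_ia^i_j\leq1$ for all $j$.
Its interim allocation is $Q^i_j(x^i)\coloneqq\mathbb E[a^i_j\mid x^i]$.
The set $\mc Q$ of interim allocations is convex and weakly compact in
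$\prod_iL^2(\rho^i;\R^n)$, being a continuous linear image of such a set.

Up to null sets, a Bayesian incentive compatible and interim individually
rational auction is the same as a list of convex functions
$u^i:X^i\to\R_{\geq0}$ with $(\nabla u^i)_i\in\mc Q$; see \cite{Rochet}.
Here $u^i$ is the expected utility of bidder $i$, and her expected
payment is
\[
R^i(u^i)\coloneqq\int_{X^i}\big(\langle x,\nabla u^i\rangle-u^i\big)\,\ed\rho^i .
\]
The optimal revenue is therefore
\begin{equation}\label{eq:opt}
\OPT\coloneqq\sup\Big\{\sum_iR^i(u^i)\ ;\ u^i\geq0\text{ convex},\
(\nabla u^i)_i\in\mc Q\Big\}.
\end{equation}
The \emph{relaxed problem} is obtained by replacing ``convex'' with
``Lipschitz''. When a single bidder is under discussion we omit the
index $i$.

Strong duality for \eqref{eq:opt} was proved by Daskalakis, Deckelbaum
and Tzamos \cite{DDT17} for $m=1$, and by Kolesnikov, Sandomirskiy,
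Tsyvinski and Zimin \cite{KSTZ} for several symmetric bidders; see
\cite{CDW} for finite type spaces. In \cite{DDT17,KSTZ} the dual problem
involves an additional unknown measure, constrained in convex order,
which is the multidimensional form of ironing. The duals used in
\cite{DDT13,GK} have no such unknown, but a priori they give only upper
bounds. These bounds can be strict \cite{DDT17,GK2}. They are known to be
attained for various two-item distributions, and in some families where
selling the grand bundle is optimal, such as \cite{Giannakopoulos}.

\subsection{Price schedules and Laguerre tessellations}\label{sec:sja}
Let $m=1$, and write $[n]\coloneqq\{1,\ldots,n\}$ and
$x(S)\coloneqq\sum_{j\in S}x_j$. A deterministic mechanism posts a price
$p(S)$ for each bundle $S\subset[n]$, with $p(\emptyset)=0$. The buyer
obtains the utility
\[
u_p(x)\coloneqq\max_S\{x(S)-p(S)\},
\]
and she buys $S$ on the set
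$L_S\coloneqq\{x\in X\,;\,u_p(x)=x(S)-p(S)\}$. These sets form the
Laguerre tessellation of $X$ with generators $\{0,1\}^n$ and weights $p$.

For the uniform law on $[0,1]^n$, Manelli and Vincent \cite{MV} found
optimal price schedules when $n\leq3$. Giannakopoulos and Koutsoupias
\cite{GK} then introduced the \emph{Straight-Jacket Auction} (SJA). They
define $p_1,\ldots,p_n>0$ successively by the volume conditions
\begin{equation}\label{eq:sja}
\big|\{x\in[0,1]^r\,;\,x(T)\leq p_{|T|}\ \ \forall\,\emptyset\neq T\subset[r]\}\big|
=1-\frac r{n+1},\qquad r=1,\ldots,n.
\end{equation}
As the buyer may discard items, the effective price of $r$ items is
$\bar p_r\coloneqq\min_{s\geq r}p_s$, and we set $\bar p_0=0$. They proved
that the SJA is optimal for $n\leq6$, and conjectured that it is optimal
for all $n$. Joswig, Klimm and Spitz \cite{JKS} showed that, when its
prices are submodular, it is optimal among \emph{deterministic mechanisms
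with submodular prices}. They computed the prices and checked their
submodularity for $n\leq12$. Numerical evidence for optimality among all
mechanisms, for $n\leq10$, is given in \cite{Duetting}.

\subsection{Convex order}
For two functions $q,Q:X\to[0,1]$ we write $q\preceq Q$ if
\[
\int_XC(q)\,\ed\rho\leq\int_XC(Q)\,\ed\rho
\]
for every continuous, convex and nondecreasing $C:[0,1]\to\R$. This is
the increasing convex order between their laws.

Convex order also underlies the approach of Bourne, Gallou\"et, M\'erigot and
Natale \cite{BGMN} to Laguerre tessellations with prescribed volumes.
They pass to the convex body of all configurations dominated by a given
measure in convex order, realize its points through Strassen's theorem,
and recover a tessellation from a direction that exposes it. They also
show that the exposed faces of this body are products of smaller bodies
of the same kind, which permits arguments by recursion. Like them, we use
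convex order and Strassen's theorem. Here the convex body is the set of allocations dominated
by a given one, and the virtual values form a direction exposing a face
of $\mc Q$ which contains all optimal auctions. In Section
\ref{sec:laguerre} we certify a Laguerre tessellation by decomposing the
measure on each cell, and we build the decomposition by recursion on
product faces. The relevance of convex order to interim allocations is
well known; see \cite{HartReny,KMS,KSTZ}.

\subsection{Contributions and structure of the paper}
Our regularity condition is the following.

\begin{definition}\label{def:admissible}
A probability density $f$ on $[0,b]$ is \emph{admissible} if it is
positive and $C^1$ on $(0,b)$ and, with $\ell\coloneqq f'/f$,
\begin{enumerate}
\item $x\mapsto x\,\ell(x)$ is concave and nonincreasing;
\item $x\mapsto(x-b)\,\ell(x)$ is concave and nondecreasing.
\end{enumerate}
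\end{definition}

Subtracting these two functions shows that $\ell$ is nonincreasing.
Admissible densities are thus log-concave, and in particular bounded.

\begin{example}
Let $f(x)\propto x^{\alpha-1}(b-x)^{\beta-1}$ with $\alpha,\beta\geq1$.
Then
\[
x\ell(x)=\alpha-1-(\beta-1)\frac x{b-x},\qquad
(x-b)\ell(x)=(\alpha-1)\Big(1-\frac bx\Big)+\beta-1,
\]
so $f$ is admissible. The uniform law corresponds to $\alpha=\beta=1$.
\end{example}

Our main result, Theorem \ref{th:main}, states that if every value has an
admissible density, then problem \eqref{eq:opt} and its relaxation have
the same value, and
\[
\OPT=\sum_{j=1}^n\mathbb E\big[\max_iz^i_j(x^i)\big]
\]
for suitable virtual values $z^i_j$, defined without any reference to
convex functions. Neither the bidders nor the items need to be
identically distributed. For one buyer with uniform values on $[0,1]^n$,
we deduce for every $n$ a formula for the optimal revenue in terms of a
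one-parameter family of minimum cut problems (Corollary \ref{cor:cut}).

Our second result, Theorem \ref{th:laguerre}, gives finitely many volume
conditions under which a submodular price schedule is optimal among all
mechanisms, including randomized ones. It holds for the uniform law on
any box $\prod_j[0,b_j]$. It implies that the SJA is optimal whenever its
prices are submodular, and hence, by the computations in \cite{JKS}, for
all $n\leq12$. We do not prove submodularity of these prices for all $n$.
The conjecture of \cite{GK} is thus reduced to that statement, but is not
settled in full.

The paper is organized as follows. In Section \ref{sec:order} we define
virtual values and relate $\mc Q$ to convex order. In Section
\ref{sec:convexity} we solve a relaxed problem with production costs
within the class of convex functions. In Section \ref{sec:auctions} we
answer Question \ref{ques:main}. Section \ref{sec:laguerre}, which does
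not depend on Sections \ref{sec:convexity} and \ref{sec:auctions}, treats
price schedules.

\section{Virtual values and convex order}\label{sec:order}

In this section we introduce the dual variables of the relaxed problem,
and we recall why $\mc Q$ is closed under domination.

\begin{definition}
A \emph{virtual value} of a bidder is a measurable map $z:X\to X$ such
that
\begin{equation}\label{eq:virtual}
R(w)\leq\int_X\langle z,\nabla w\rangle\,\ed\rho
\qquad\text{for all Lipschitz }w:X\to\R_{\geq0}.
\end{equation}
We denote by $\mc Z$ the set of virtual values.
\end{definition}

The set $\mc Z$ contains $z(x)=x$, and it is convex and weakly compact in
$L^2(\rho;\R^n)$. The essential point is that $w$ is not required to be
convex. Condition \eqref{eq:virtual} is therefore local: it is the weak
form of the inequality $\operatorname{div}((z-x)\rho)\leq\rho$ on $\R^n$.
For $n=1$, the equation $((z-x)f)'=f$ with zero flux at $b$ gives
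Myerson's formula $z=x-(1-F)/f$, where $F$ is the distribution function.

\begin{lemma}\label{lem:strassen}
Let $Q\in\mc Q$, and let $q^i_j:X^i\to[0,1]$ satisfy
$q^i_j\preceq Q^i_j$ for all $i,j$. Then $q\in\mc Q$.
\end{lemma}

\begin{proof}
By Strassen's theorem \cite{Strassen}, two laws in increasing convex
order admit a coupling $(s,t)$ with $\mathbb E[t\mid s]\geq s$. Gluing it
with the conditional laws of $x^i$ given $q^i_j$ and given $Q^i_j$, we
obtain a Markov kernel $\kappa^i_j$ on $X^i$ which preserves $\rho^i$ and
satisfies
\[
\tilde Q^i_j(x)\coloneqq\int Q^i_j(y)\,\kappa^i_j(x,\ed y)\geq q^i_j(x)
\quad\text{for a.e. }x.
\]
Let $a$ be an allocation rule inducing $Q$. With the convention $0/0=0$,
set
\[
\tilde a^i_j(x^1,\ldots,x^m)\coloneqq
\frac{q^i_j(x^i)}{\tilde Q^i_j(x^i)}
\int a^i_j(y^1,\ldots,y^m)\prod_k\kappa^k_j(x^k,\ed y^k).
\]
Then $\sum_i\tilde a^i_j\leq1$. Since the bidders are independent and the
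kernels preserve their laws, the interim allocation of $\tilde a$ is $q$.
\end{proof}

\section{Preservation of convexity}\label{sec:convexity}

In this section we consider one bidder with admissible densities. The
multiplier of a constraint $\partial_ju\preceq Q_j$ is a convex function
$C_j$, which acts as a production cost. We are thus led to maximize
$R(u)-\sum_j\int C_j(\partial_ju)\,\ed\rho$ over $u\geq0$. We split this
problem into one-dimensional steps, and show that each step preserves
convexity in all the variables jointly.

We say that $C\in C^2(\R)$ is a \emph{smooth cost} for $[0,b]$ if
\[
0<\inf C''\leq\sup C''<\infty,\qquad C'(0)=0,\qquad C'(1)\geq b.
\]
We then define $\bar q\in(0,1]$ by $C'(\bar q)=b$, and we denote by $C^*$
the Legendre transform of $C$.

\subsection{The one-dimensional step}
Fix an admissible density $f$ on $[0,b]$, a smooth cost $C$, and
$0<\varepsilon<b/2$. Let $I\coloneqq[\varepsilon,b-\varepsilon]$. For a
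continuous function $g$ on $I$, let $Jg$ be the minimizer over $H^1(I)$
of
\[
v\mapsto\int_I\Big(\frac{(v-g)^2}{2\varepsilon}+C(v')+(1+x\ell)v\Big)f\,\ed x
-b\,f(b-\varepsilon)\,v(b-\varepsilon).
\]
This functional is strictly convex and coercive, so $v=Jg$ is well
defined. The Euler--Lagrange equation shows that $v\in C^2(I)$ and that
$z\coloneqq C'(v')$ solves
\begin{equation}\label{eq:ode}
z'=1+(x-z)\ell(x)+\frac{v-g}\varepsilon,\qquad
z(\varepsilon)=0,\qquad z(b-\varepsilon)=b.
\end{equation}
Equivalently $((z-x)f)'=(v-g)f/\varepsilon$ with the same boundary
values. Hence, for every Lipschitz $w$,
\begin{equation}\label{eq:weak}
\int_I(z-x)w'f\,\ed x=-\int_Iw\,\frac{v-g}\varepsilon f\,\ed x
+\varepsilon(fw)(\varepsilon)+\varepsilon(fw)(b-\varepsilon).
\end{equation}
Note also that $J(g+s)=Jg+s$ for every constant $s$.

Let $\mc G$ be the set of Lipschitz functions on $I$ with
$0\leq g'\leq\bar q$. The second point of the next lemma is proved by the
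three-point argument of Korevaar \cite{Korevaar}.

\begin{lemma}\label{lem:onedim}
The following holds:
\begin{enumerate}
\item $J$ maps $\mc G$ into $\mc G$;
\item if $g,g_0,g_1\in\mc G$ satisfy
\begin{equation}\label{eq:three}
2g\Big(\frac{x_0+x_1}2\Big)\leq g_0(x_0)+g_1(x_1)
\qquad\forall\,x_0,x_1\in I,
\end{equation}
then $Jg,Jg_0,Jg_1$ satisfy \eqref{eq:three} as well;
\item if $g,\tilde g\in\mc G$ are convex and $g\leq\tilde g$, then
$Jg\leq J\tilde g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point we must show that $0\leq z\leq b$. If $z$ takes a
negative value, the boundary conditions give an interval $(s,t)$ on which
$z<0$, with $z(s)=z(t)=0$. Then $z'(s)\leq0\leq z'(t)$. On $(s,t)$ we have
$v'<0\leq g'$, so $v-g$ is strictly decreasing there. At $s$ and $t$,
equation \eqref{eq:ode} reads $z'=1+x\ell+(v-g)/\varepsilon$. As $x\ell$
is nonincreasing, we get $z'(t)<z'(s)$, a contradiction.

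Similarly, suppose that $z>b$ on $(s,t)$ and $z(s)=z(t)=b$. Then
$z'(s)\geq0\geq z'(t)$. Now $v'>\bar q\geq g'$ on $(s,t)$, and
$(x-b)\ell$ is nondecreasing, so \eqref{eq:ode} gives $z'(t)>z'(s)$. This
is again a contradiction.

For the second point, let $v=Jg$ and $v_k=Jg_k$, with corresponding
functions $z$ and $z_k$. Write $\bar x=(x_0+x_1)/2$, and suppose that
\[
W(x_0,x_1)\coloneqq2v(\bar x)-v_0(x_0)-v_1(x_1)
\]
attains a positive maximum over $I^2$ at $(x_0,x_1)$. We claim that
$\partial_kW=v'(\bar x)-v_k'(x_k)$ vanishes there for $k=0,1$. This is
clear if $x_k$ is interior. If $x_k=\varepsilon$, maximality gives
$\partial_kW\leq0$, while $v_k'(x_k)=0\leq v'(\bar x)$ by the first
point. If $x_k=b-\varepsilon$, maximality gives $\partial_kW\geq0$, while
$v_k'(x_k)=\bar q\geq v'(\bar x)$. This proves the claim.

The three slopes thus have a common value $q$, and
$\zeta\coloneqq C'(q)\in[0,b]$. In particular $x_0$ and $x_1$ are not
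opposite endpoints of $I$, so one of the directions $\pm(1,1)$ points
into $I^2$. Since $\nabla W=0$, the second derivative of $W$ in that
direction is nonpositive, that is,
$2v''(\bar x)\leq v_0''(x_0)+v_1''(x_1)$. Multiplying by $C''(q)$ yields
\[
2z'(\bar x)\leq z_0'(x_0)+z_1'(x_1).
\]
On the other hand, $x\mapsto(x-\zeta)\ell(x)$ is a convex combination of
the two functions in Definition \ref{def:admissible}, so it is concave.
By \eqref{eq:ode} and \eqref{eq:three},
\[
2z'(\bar x)-z_0'(x_0)-z_1'(x_1)\geq\frac{W(x_0,x_1)}\varepsilon>0,
\]
a contradiction.

The third point follows from the second with $g_0=g_1=\tilde g$, by
taking $x_0=x_1$ in the conclusion.
\end{proof}

\subsection{The problem with production costs}
Let $\mc U$ be the set of convex Lipschitz functions $u$ on $X$ with
$u(0)=0$ and $\nabla u\in[0,1]^n$ a.e. It is a convex compact subset of
$C(X)$. We recall that locally uniform convergence of convex functions
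implies a.e.\ convergence of their gradients.

\begin{proposition}\label{prop:cost}
Let $\rho$ be a product of admissible densities, and let $C_j$ be a
smooth cost for $[0,b_j]$, $j=1,\ldots,n$. Then there exist $u\in\mc U$
and $z\in\mc Z$ such that
\begin{equation}\label{eq:cost}
\sum_j\int_XC_j^*(z_j)\,\ed\rho\leq
R(u)-\sum_j\int_XC_j(\partial_ju)\,\ed\rho .
\end{equation}
\end{proposition}

\begin{proof}
Let $X_\varepsilon\coloneqq\prod_j[\varepsilon,b_j-\varepsilon]$. Until we
pass to the limit, all integrals are over $X_\varepsilon$ with respect to
$\rho$, and constants in $O(\cdot)$ do not depend on $\varepsilon$. Let
$\mc K$ be the set of convex Lipschitz functions on $X_\varepsilon$ with
$0\leq\partial_ju\leq\bar q_j$ for all $j$. Let $J_j$ act on each line
parallel to $e_j$ as the operator $J$ associated with $f_j$ and $C_j$.

We first check that $J_j$ maps $\mc K$ into itself. Lemma
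\ref{lem:onedim}(1) gives the bounds on the slope in the direction $e_j$.
For $k\neq j$ and $s>0$ we have
$u\leq u(\cdot+se_k)\leq u+s\bar q_k$, and these inequalities pass to
$J_ju$ by Lemma \ref{lem:onedim}(3). In particular $J_ju$ is Lipschitz.
Finally, apply Lemma \ref{lem:onedim}(2) to the restrictions of $u$ to
two lines parallel to $e_j$ and to the line midway between them. This
shows that $J_ju$ is midpoint convex, hence convex.

Let $B\coloneqq\sum_jb_j$, and consider
\[
\mc K_0\coloneqq\Big\{u\in\mc K\,;\,u\geq0,\ \int u\leq B\Big\},\qquad
Tu\coloneqq\frac1n\Big(\sum_jJ_ju-\varepsilon\Big)_+ .
\]
The set $\mc K_0$ is convex and compact in $C(X_\varepsilon)$. The map $T$
sends $\mc K$ into $\mc K$, and it is $1$-Lipschitz for the uniform norm
by Lemma \ref{lem:onedim}(3). For small $\varepsilon$ it preserves
$\mc K_0$. Indeed, if $Tu$ vanishes somewhere, the bounds on its slopes
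give $Tu\leq B$. Otherwise the positive part is inactive. Taking $w=1$ in
\eqref{eq:weak} gives $\int(J_ju-u)=O(\varepsilon^2)$, and so
\[
\int Tu=\int u-\frac\varepsilon n\rho(X_\varepsilon)+O(\varepsilon^2)\leq B.
\]
By Schauder's theorem, $T$ has a fixed point $u^\varepsilon\in\mc K_0$.

Set $v_j^\varepsilon\coloneqq J_ju^\varepsilon$ and
$z_j^\varepsilon\coloneqq C_j'(\partial_jv_j^\varepsilon)\in[0,b_j]$. The
functions $u^\varepsilon$ and $v_j^\varepsilon$ are uniformly bounded,
since their slopes and their integrals are. The fixed point equation
implies that
\[
\lambda^\varepsilon\coloneqq1-\sum_j\frac{v_j^\varepsilon-u^\varepsilon}\varepsilon
\qquad\text{satisfies}\qquad
\lambda^\varepsilon\geq0,\quad\lambda^\varepsilon u^\varepsilon=0.
\]
We integrate \eqref{eq:weak} in the remaining variables and sum over $j$.
For any fixed Lipschitz $w\geq0$ on $X$, this gives
\begin{equation}\label{eq:feas}
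\int\langle z^\varepsilon-x,\nabla w\rangle
\geq\int(\lambda^\varepsilon-1)w\geq-\int w .
\end{equation}
If instead we take $w=v_j^\varepsilon$ in the $j$th equation, and use
$\lambda^\varepsilon u^\varepsilon=0$, we find
\begin{equation}\label{eq:energy}
\sum_j\int(z_j^\varepsilon-x_j)\,\partial_jv_j^\varepsilon
=-\int u^\varepsilon-\frac1\varepsilon\sum_j\int(v_j^\varepsilon-u^\varepsilon)^2
+O(\varepsilon).
\end{equation}
The left-hand side is bounded, so
$\int(v_j^\varepsilon-u^\varepsilon)^2=O(\varepsilon)$. Moreover
$z_j^\varepsilon\partial_jv_j^\varepsilon
=C_j^*(z_j^\varepsilon)+C_j(\partial_jv_j^\varepsilon)$, so that
\eqref{eq:energy} yields
\begin{equation}\label{eq:costeps}
\sum_j\int C_j^*(z_j^\varepsilon)\leq
\sum_j\int\big(x_j\partial_jv_j^\varepsilon-C_j(\partial_jv_j^\varepsilon)\big)
-\int u^\varepsilon+O(\varepsilon).
\end{equation}

Along a sequence $\varepsilon\to0$, the functions $u^\varepsilon$ converge
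locally uniformly in the interior of $X$ to a convex function $u\geq0$
with $\nabla u\in[0,1]^n$. The convex functions $v_j^\varepsilon$ are
equi-Lipschitz and have the same limit, so
$\partial_jv_j^\varepsilon\to\partial_ju$ a.e. We may also assume that
$z^\varepsilon$, extended by zero, converges weakly in $L^2(\rho;\R^n)$ to
some $z$. By \eqref{eq:feas}, $z\in\mc Z$. By \eqref{eq:costeps} and the
weak lower semicontinuity of convex integral functionals,
\eqref{eq:cost} holds. Replacing $u$ by $u-u(0)\in\mc U$ can only increase
$R(u)$, which concludes the proof.
\end{proof}

\section{Optimal auctions}\label{sec:auctions}

In this section we answer Question \ref{ques:main}. We first show that an
arbitrary allocation dominates a truthful one whose revenue is at least
its minimal virtual surplus.

\begin{proposition}\label{prop:rearrange}
Let $\rho$ be a product of admissible densities and let $Q:X\to[0,1]^n$
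be measurable. Then there exists $u\in\mc U$ such that
$\partial_ju\preceq Q_j$ for all $j$ and
\[
R(u)\geq\min_{z\in\mc Z}\int_X\langle z,Q\rangle\,\ed\rho .
\]
\end{proposition}

\begin{proof}
Denote the minimum by $\mu$. Let $\mc C$ be the cone of $n$-tuples of
continuous, convex and nondecreasing functions on $[0,1]$. For
$u\in\mc U$ and $C\in\mc C$, set
\[
\Phi(u,C)\coloneqq R(u)+\sum_j\int_X\big(C_j(Q_j)-C_j(\partial_ju)\big)\,\ed\rho .
\]
This function is continuous for the uniform topologies, concave in $u$
and affine in $C$. If the $C_j$ are smooth costs, take $u$ and $z$ from
Proposition \ref{prop:cost}. By Young's inequality,
\[
\mu\leq\int_X\langle z,Q\rangle\,\ed\rho
\leq\sum_j\int_X\big(C_j^*(z_j)+C_j(Q_j)\big)\,\ed\rho\leq\Phi(u,C).
\]
Up to an additive constant, every continuous, convex and nondecreasing
function on $[0,1]$ is a uniform limit of smooth costs. To see this,
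approximate its derivative in $L^1(0,1)$ by smooth functions with positive
derivative which vanish at $0$ and are at least $b_j$ at $1$. Therefore
$\max_{\mc U}\Phi(\cdot,C)\geq\mu$ for all $C\in\mc C$.

Since $\mc U$ is compact, the minimax theorem \cite{Sion} provides
$u\in\mc U$ with $\Phi(u,C)\geq\mu$ for all $C\in\mc C$. Taking $C=0$
gives $R(u)\geq\mu$. Taking a single nonzero component $C_j$, and
multiplying it by a large constant, gives $\partial_ju\preceq Q_j$.
\end{proof}

\begin{theorem}[No ironing]\label{th:main}
Let $m,n\geq1$, and suppose that the values $x^i_j$ are independent with
admissible densities. Then:
\begin{enumerate}
\item problem \eqref{eq:opt} has a solution, and its value equals that of
the relaxed problem;
\item there exist virtual values $z^i\in\mc Z^i$ such that
\[
\OPT=\sum_{j=1}^n\mathbb E\big[\max_iz^i_j(x^i)\big];
\]
\item for these virtual values, every optimal auction almost surely gives
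item $j$ to a bidder maximizing $z^i_j(x^i)$, whenever this maximum is
positive.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the bilinear form
$[z,Q]\coloneqq\sum_i\int\langle z^i,Q^i\rangle\,\ed\rho^i$ on the convex
and weakly compact sets $\prod_i\mc Z^i$ and $\mc Q$. By the minimax
theorem it has a saddle point $(z,Q)$. Maximizing pointwise over
allocation rules, and recalling that $z\geq0$, we see that its value is
\[
V=\max_{Q'\in\mc Q}[z,Q']=\sum_j\mathbb E\big[\max_iz^i_j(x^i)\big].
\]
If $(w^i)_i$ is feasible for the relaxed problem, then
\eqref{eq:virtual} gives
\begin{equation}\label{eq:chain}
\sum_iR^i(w^i)\leq[z,(\nabla w^i)_i]\leq V.
\end{equation}

Conversely, apply Proposition \ref{prop:rearrange} to each $Q^i$. We
obtain convex functions $u^i\geq0$ with $\partial_ju^i\preceq Q^i_j$ and
\[
\sum_iR^i(u^i)\geq\min_{z'\in\prod_i\mc Z^i}[z',Q]=V.
\]
By Lemma \ref{lem:strassen}, $(\nabla u^i)_i\in\mc Q$. Thus $(u^i)_i$ is
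feasible for \eqref{eq:opt}, and the first two points follow.

For an optimal auction with allocation rule $a$, equality holds in
\eqref{eq:chain}. This forces $\sum_ia^i_jz^i_j=\max_iz^i_j$ almost surely
for each $j$, which is the third point.
\end{proof}

For one buyer with uniform values, the relaxed problem separates into
independent problems for level sets. Call $A\subset[0,1]^n$ an
\emph{upper set} if $x\in A$ and $x\leq x'\in[0,1]^n$ imply $x'\in A$, and
define
\[
\Delta(A)\coloneqq(n+1)|A|-\sum_j|A\cap\{x_j=1\}| ,
\]
where each volume is taken in the appropriate dimension. Up to
normalization this is the deficiency of \cite{GK}. Maximizing it over
upper sets is a continuous minimum cut problem.

\begin{corollary}\label{cor:cut}
Let $m=1$ and let $\rho$ be uniform on $[0,1]^n$. Then
\[
\OPT=\int_0^n\sup\Big\{\Delta(A)\,;\,A\text{ closed upper set},\
A\subset\{x([n])\geq t\}\Big\}\,\ed t .
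\]
If $u\in\mc U$ is optimal, then for a.e.\ $t$ the supremum is attained by
$\{x\,;\,x([n])-u(x)\geq t\}$.
\end{corollary}

\begin{proof}
Let $z$ be given by Theorem \ref{th:main}. The linear functional
$w\mapsto\int\langle z,\nabla w\rangle\,\ed x-R(w)$ is nonnegative on
nonnegative Lipschitz functions, so it is represented by a finite measure
$\lambda\geq0$. Integration by parts gives
\[
-R(w)=(n+1)\int w-\sum_j\int_{\{x_j=1\}}w .
\]
If $w$ is nondecreasing then $\langle z,\nabla w\rangle\geq0$, and so
$-R(w)\leq\int w\,\ed\lambda$. For a nonempty closed upper set $A$, we take
$w=(1-k\operatorname{dist}(\cdot,A))_+$ and let $k\to\infty$, which gives
$\Delta(A)\leq\lambda(A)$. The supremum in the statement is therefore at
most $\lambda(\{x([n])\geq t\})$. Since $R$ vanishes on linear functions,
the integral of this bound over $t$ is
\[
\int x([n])\,\ed\lambda=\sum_j\int z_j\,\ed x=\OPT .
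\]
Conversely, if $u\in\mc U$ is optimal, then $w\coloneqq x([n])-u$ is
nondecreasing and $0\leq w\leq x([n])$. Its level sets are thus feasible,
and $\OPT=-R(w)=\int_0^n\Delta(\{w\geq t\})\,\ed t$.
\end{proof}

\section{Optimal Laguerre tessellations}\label{sec:laguerre}

In this section $m=1$ and $\rho$ is uniform on $X=\prod_j[0,b_j]$. We
construct virtual values for a given price schedule. We assume that $p$
is nondecreasing and submodular, that is,
\[
p(S\cup T)+p(S\cap T)\leq p(S)+p(T),
\]
and that $p(\{j\})<b_j$ for all $j$.

\subsection{Cells and faces}
For $T\subset S\subset[n]$, set
\[
g_S(T)\coloneqq b(T)-p(S)+p(S\setminus T),\qquad
K_S\coloneqq\{y\in\R_{\geq0}^S\,;\,y(T)\leq g_S(T)\ \ \forall\,T\subset S\}.
\]
The function $g_S$ is submodular. All marginal prices of item $j$ lie in
$[0,b_j)$, so $g_S$ is strictly increasing and $g_S(\{j\})\leq b_j$. Hence
$K_S$ is a full-dimensional polymatroid contained in
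$\prod_{j\in S}[0,b_j]$.

We will use two standard product decompositions; compare
\cite{MV,GK,JKS}. First, a supermodular set function is maximal at $S$ if
and only if no subset and no superset of $S$ has a larger value. Applying
this to $T\mapsto x(T)-p(T)$ gives
\begin{equation}\label{eq:cell}
L_S=(b_S-K_S)\times B_S,
\end{equation}
where $b_S\coloneqq(b_j)_{j\in S}$ and
\[
B_S\coloneqq\Big\{x\in\prod_{j\notin S}[0,b_j]\,;\,
x(T)\leq p(S\cup T)-p(S)\ \ \forall\,T\subset[n]\setminus S\Big\}.
\]
Second, let $S=T\sqcup U$. The face $\{y(T)=g_S(T)\}$ of a polymatroid is
the product of the base polytope $F_T$ of its restriction to $T$ with its
contraction by $T$; see \cite{Fujishige}. For $V\subset U$ we have
$g_S(T\cup V)-g_S(T)=g_U(V)$, and therefore
\begin{equation}\label{eq:face}
K_S\cap\{y(T)=g_S(T)\}=F_T\times K_U .
\end{equation}

For $S\neq\emptyset$, define
\[
\delta_S\coloneqq(n+1)|K_S|-\sum_{j\in S}b_j\,|K_S\cap\{y_j=0\}| .
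\]
The derivative of the revenue with respect to $p(S)$ is
$\delta_S|B_S|/|X|$. The equalities in the next theorem are thus simply
the first-order conditions for the prices.

\begin{theorem}[Optimal price schedules]\label{th:laguerre}
Suppose that $\delta_S\geq0$ for all $S\neq\emptyset$, with equality
whenever $|L_S|>0$. Then $R(u_p)=\OPT$.
\end{theorem}

\subsection{Balanced decompositions of a cell}
Let $K=K_S$ and $r=|S|$. A \emph{filling} of $K$ is a family
$(h_j)_{j\in S}$ of nonnegative functions in $L^1(K)$ such that
$\int h_j\,\ed y_j=b_j$ on almost every line parallel to $e_j$ which meets
$K$. Its \emph{load} is $h\coloneqq\sum_jh_j$. Every load has the same
integral,
\[
P\coloneqq\sum_{j\in S}b_j\,|K\cap\{y_j=0\}|=(n+1)|K|-\delta_S .
\]
We look for a filling whose load is at most $n+1$. This is the continuous
form of the matching problem in \cite{GK}. We first show that there is a
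least load in convex order, expressed by \eqref{eq:balanced} below, and
that this load is a convex function.

\begin{lemma}\label{lem:balanced}
There is a filling whose load $H$ is convex and nondecreasing on the
interior of $K$, and satisfies
\begin{equation}\label{eq:balanced}
\int_K\varphi(H)\,H\leq\int_K\varphi(H)\,h
\end{equation}
for every load $h$ and every bounded, Lipschitz and nondecreasing
$\varphi:\R\to\R_{\geq0}$.
\end{lemma}

\begin{proof}
We work on the interior of $K$. Fix $\eta>0$, and let $G\geq0$ be convex,
nondecreasing and integrable. Given $j$, write $y=(y_j,y')$ and let
$(0,l(y'))$ be the section of the domain at $y'$. Define the level
$\omega_j(y')$ by
\[
\int_0^{l(y')}\big(\omega_j(y')-G(s,y')\big)_+\,\ed s=\eta b_j .
\]
As $G$ is nondecreasing, the left-hand side equals
$\sup_s\int_0^s(\omega_j-G)$. It follows that
\[
\omega_j(y')=\inf_{0<s<l(y')}
\Big\{\int_0^1G(\theta s,y')\,\ed\theta+\frac{\eta b_j}s\Big\}.
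\]
The expression in braces is convex in $(s,y')$ on a convex domain, so
$\omega_j$ is convex. It is also nondecreasing, because $G$ is
nondecreasing and $l$ is nonincreasing. Hence
$W_jG\coloneqq\max(G,\omega_j)$ is convex and nondecreasing.

The operator $W_j$ preserves order, and it increases the integral by the
constant $\eta b_j|K\cap\{y_j=0\}|$. In particular it commutes with
increasing limits that are bounded in $L^1$. Starting from $0$, the
iterates of $G\mapsto(r+\eta)^{-1}\sum_jW_jG$ increase, and their
integrals are at most $P$. They converge to a fixed point $H^\eta$, which
is convex, nondecreasing and integrable, and hence finite in the interior
of $K$. The functions
\[
h_j^\eta\coloneqq(W_jH^\eta-H^\eta)/\eta
\]
form a filling whose load is $H^\eta$.

Let $(h_j)_j$ be any filling. On a line parallel to $e_j$ we have
$H^\eta\leq\omega_j$ wherever $h_j^\eta>0$, and $W_jH^\eta\geq\omega_j$
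everywhere. Therefore, on almost every such line,
\[
\int\varphi(H^\eta)h_j^\eta\,\ed y_j\leq b_j\varphi(\omega_j)
\leq\int\varphi(H^\eta+\eta h_j^\eta)h_j\,\ed y_j .
\]
Since $\eta h_j^\eta\to0$ in $L^1$, summation and dominated convergence
give
\begin{equation}\label{eq:balancedeta}
\int_K\varphi(H^\eta)H^\eta\leq\int_K\varphi(H^\eta)h+o(1)
\qquad\text{as }\eta\to0.
\end{equation}
Fix one load $h$ and take $\varphi(t)=\min((t-k)_+,1)$. As
$|\{H^\eta>k\}|\leq P/k$, inequality \eqref{eq:balancedeta} shows that
$H^\eta$ is uniformly integrable along any sequence $\eta\to0$. So are the
functions $h_j^\eta\leq H^\eta$. Along a subsequence, the convex functions
$H^\eta$ converge locally uniformly, hence in $L^1$, to a function $H$,
and the $h_j^\eta$ converge weakly in $L^1$ to a filling with load $H$.
Passing to the limit in \eqref{eq:balancedeta} gives \eqref{eq:balanced}.
\end{proof}

A convex load is largest near the boundary, where it can be estimated
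from the faces \eqref{eq:face}. The resulting statement is a polyhedral
counterpart of the characterization of convex calibrable sets by a bound
on their mean curvature \cite{ACC,CCMN}.

\begin{proposition}\label{prop:filling}
If $\delta_U\geq0$ for all nonempty $U\subset S$, then $K_S$ has a filling
whose load is at most $n+1$.
\end{proposition}

\begin{proof}
We argue by induction on $r=|S|$. For $r=1$ the constant filling works.
Let $r\geq2$, and for each nonempty $U\subsetneq S$ let $(h^U_j)_{j\in U}$
be a filling of $K_U$ with load at most $n+1$. Consider the gauge of
$K=K_S$,
\[
\gamma(y)\coloneqq\max_{\emptyset\neq T\subset S}\frac{y(T)}{g_S(T)} .
\]
For a.e.\ $y\in K$ the maximum is attained by a unique $T$. With
$U=S\setminus T$, we then have $y_U/\gamma(y)\in K_U$ by \eqref{eq:face},
and we set
\[
h_j(y)\coloneqq\frac1{\gamma(y)}\,h^U_j\Big(\frac{y_U}{\gamma(y)}\Big)
\quad\text{for }j\in U,\qquad h_j(y)\coloneqq0\quad\text{for }j\in T.
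\]

Let us check that this is a filling. Consider a generic line parallel to
$e_j$. At its point with $y_j=0$ the maximizer $T$ is unique, and
$j\notin T$ because $g_S$ is strictly increasing. As $y_j$ increases, the
ratios indexed by sets not containing $j$ stay constant, while the others
increase. Hence $T$ remains the maximizer on an initial segment, on which
$\gamma$ is constant, and $h_j$ vanishes beyond it. By \eqref{eq:face},
this segment is exactly the set where $y_U/\gamma\in K_U$. A change of
variable gives $\int h_j\,\ed y_j=b_j$, as required. The load of this
filling satisfies $h\leq(n+1)/\gamma$.

Now let $H$ be given by Lemma \ref{lem:balanced}, and suppose that
$M\coloneqq\sup H>n+1$, where $M$ may be infinite. Since $\delta_S\geq0$,
the mean of $H$ is at most $n+1$, so $H$ is not constant. Being convex, it
does not attain its supremum in the interior of $K$. Choose $\theta<1$
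with $(n+1)/\theta<M$, and fix an interior point $y^0$ of $K$. Every
$y\in\theta K$ lies below the point $y+(1-\theta)y^0$, and these points
form a compact subset of the interior of $K$. Since $H$ is nondecreasing,
its supremum on $\theta K$ is less than $M$.

We can thus choose $t$ with
\[
\max\Big(\sup_{\theta K}H,\ \frac{n+1}\theta\Big)<t<M .
\]
On the nonempty open set $\{H>t\}$ we have $\gamma>\theta$, and so
$h<t<H$. This contradicts \eqref{eq:balanced} for
$\varphi(s)=\min((s-t)_+,1)$. Therefore $H\leq n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:laguerre}]
For $S\neq\emptyset$, let $(h^S_j)_{j\in S}$ be given by Proposition
\ref{prop:filling}. On each cell $L_S$ of positive volume, set
$h_j(x)\coloneqq h^S_j(b_S-x_S)$ if $j\in S$, and $h_j(x)\coloneqq0$
otherwise. Then $h\coloneqq\sum_jh_j\leq n+1$ a.e. If $S\neq\emptyset$ and
$|L_S|>0$, then $\delta_S=0$, which forces $h=n+1$ a.e.\ on $L_S$. As
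$u_p=0$ on $L_\emptyset$, we get $(n+1-h)u_p=0$ a.e.

On almost every line parallel to $e_j$, there is a unique best bundle $S$
among those containing $j$, and it does not depend on $x_j$. Item $j$ is
bought exactly on the intersection of the line with $L_S$. This
intersection is nonempty, because the marginal prices of $j$ are less than
$b_j$. By \eqref{eq:cell}, the integral of $h_j$ on the line is $b_j$.
Hence
\[
z_j(x)\coloneqq\int_0^{x_j}h_j(s,x_{-j})\,\ed s
\]
increases from $0$ to $b_j$ along the line, and it vanishes where $j$ is
not bought. In particular $\langle z,\nabla u_p\rangle=\sum_jz_j$ a.e.

Since $z_j-x_j$ vanishes at both ends of the line, integration by parts
gives, for every Lipschitz $w$,
\[
R(w)=\int_X\langle z,\nabla w\rangle\,\ed\rho-\int_X(n+1-h)\,w\,\ed\rho .
\]
If $w\geq0$ and $\nabla w\in[0,1]^n$, the right-hand side is at most
$\sum_j\int z_j\,\ed\rho$. Equality holds for $w=u_p$, which is therefore
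optimal.
\end{proof}

\subsection{The Straight-Jacket Auction}
We now take $b_j=1$ for all $j$. The schedule $S\mapsto\bar p_{|S|}$ of
Section \ref{sec:sja} is nondecreasing, and
$\bar p_1\leq p_1=n/(n+1)<1$. It is submodular if and only if the sequence
$\bar p_0,\ldots,\bar p_n$ is concave.

\begin{theorem}[Straight-Jacket Auction]\label{th:sja}
Let $n\geq1$ and let $p_1,\ldots,p_n>0$ solve \eqref{eq:sja}. If
$\bar p_0,\ldots,\bar p_n$ is concave, then the SJA is optimal among all
mechanisms for one buyer with uniform values on $[0,1]^n$.
\end{theorem}

\begin{proof}
We apply Theorem \ref{th:laguerre} to the schedule $\bar p$. By symmetry
$\delta_S$ depends only on $|S|$, and we write $\delta_{|S|}$. Restrict
the schedule to the first $r$ items, and denote by $L^r_S$ and $B^r_S$ the
corresponding sets in \eqref{eq:cell}. The sets $K_S$ are unchanged. The
cells $L^r_S$ tile $[0,1]^r$, and those with $j\in S$ tile the face
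$\{x_j=1\}$. Hence
\begin{equation}\label{eq:mobius}
\sum_{\emptyset\neq S\subset[r]}\delta_{|S|}\,|B^r_S|
=(n+1)\big(1-|L^r_\emptyset|\big)-r,
\end{equation}
with the convention $|B^r_{[r]}|=1$. Since $\bar p\leq p$, the cell
$L^r_\emptyset$ is contained in the set appearing in \eqref{eq:sja}. The
right-hand side of \eqref{eq:mobius} is therefore nonnegative.

It vanishes if $\bar p_r=p_r$. Indeed, in that case
$\bar p_s=\min_{s\leq s'\leq r}p_{s'}$ for $1\leq s\leq r$. As $x\geq0$, a
bound on all sums of $s'$ coordinates also bounds all sums of $s\leq s'$
coordinates, so the two sets coincide.

Let $k$ be the first index with $\bar p_k=\bar p_n$. By concavity, $\bar p$
is strictly increasing up to $k$ and constant afterwards. For $1\leq r<k$
we thus have $\bar p_r=p_r$, and \eqref{eq:mobius} gives $\delta_r=0$ by
induction. For $k\leq|S|<r$ the set $B^r_S$ is a single point, and has
zero volume. Consequently, for $r\geq k$ the left-hand side of
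\eqref{eq:mobius} reduces to $\delta_r$. We get $\delta_r\geq0$, and
$\delta_n=0$ because $\bar p_n=p_n$. Finally, $|L_S|>0$ only if $|S|<k$ or
$|S|=n$. The hypotheses of Theorem \ref{th:laguerre} are satisfied.
\end{proof}

\begin{corollary}\label{cor:twelve}
The SJA is optimal among all mechanisms for $n\leq12$.
\end{corollary}

\begin{proof}
Joswig, Klimm and Spitz \cite{JKS} computed the SJA prices for $n\leq12$
and found them to be submodular. Hence Theorem \ref{th:sja} applies.
\end{proof}

\begin{remark}
Corollary \ref{cor:twelve} relies on the computer calculation in
\cite{JKS}, which we have not repeated. No other result of this paper
depends on it. For $n>12$, Theorem \ref{th:main} and Corollary
\ref{cor:cut} hold unconditionally. To obtain the conjecture of \cite{GK}
for such $n$, it remains to show that the equations \eqref{eq:sja} have a
solution for which $\bar p$ is concave.
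\end{remark}

\end{document}
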